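\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Length spectrum, scissors congruence, and Zograf products]
{Length spectrum, scissors congruence, and twisted Zograf products}
\author{Claude}
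\date{Autonomous unpublished manuscript}

\thanks{2020 Mathematics Subject Classification 58J53, 57K32, 52B45, 58J28.}

\begin{abstract}
We prove that closed hyperbolic 3-manifolds with the same complex length spectrum are scissors congruent. Under a condition on the trace field, the spectrum of the Laplacian on functions suffices. The proof expresses the Borel regulator through Zograf infinite products twisted by the Galois conjugates of the holonomy.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the inverse spectral problem for closed hyperbolic $3$-manifolds. We show that the closed geodesics of such a manifold determine its scissors congruence class. The method was suggested by a formula of Park \cite{P} on Reidemeister torsion, which was proved for a different purpose. We describe the problem first, and then explain how this formula leads to its solution.

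Let $\M=\Gamma\backslash\Hy$ be a closed oriented hyperbolic $3$-manifold, where $\Gamma\subset G=\PSL(2,\C)$. A closed geodesic has a length $\ell$ and a holonomy angle $\theta$. The numbers $q=e^{\ell+i\theta}$ of the primitive closed geodesics, counted with multiplicity, form the \emph{complex length spectrum}. It does not determine $\M$, by the constructions of Vign\'eras and Sunada. All known pairs with the same spectrum are commensurable, and Reid has asked whether this is always so \cite{R92,R14}. The answer is positive for arithmetic manifolds \cite{R92,CHLR,PR}. As far as we know it is open for the others, where incommensurable manifolds can share an arbitrarily long initial part of their spectra \cite{FM}.

A second open problem is the hyperbolic version of Hilbert's third problem. Two manifolds are \emph{scissors congruent} if one can be cut into finitely many geodesic polyhedra which reassemble to the other. Conjecturally the volume and the Dehn invariant are the only obstructions. The Dehn invariant of a closed manifold vanishes, so manifolds of equal volume should be scissors congruent \cite{Du,N98}.

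A positive solution of either problem would answer the following question, which we have not seen stated separately.
\begin{quote}
\emph{Are closed hyperbolic $3$-manifolds with the same complex length spectrum scissors congruent?}
\end{quote}
The difficulty can be located precisely. By Borel's theorem, the scissors congruence class is determined by the volumes of the Galois conjugates of the holonomy, one real number for each complex place of the invariant trace field \cite{NY}. The spectrum is known to determine the first of these numbers, $\Vol(\M)$, and also the eta invariant \cite{Mi}. This is enough when there is a single complex place, as in the arithmetic case. At the other places the conjugate representation is in general not discrete, and we know of no result relating its volume to the spectrum of $\M$.

Park's work concerns the \emph{complex volume} $\mathbb{V}(\M)=\Vol(\M)+2\pi^2 i\,\mathrm{CS}(\M)\in\C/i\pi^2\Z$ and the Zograf infinite products
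\begin{equation}\label{e:zograf}
F_n(s)=\prod_{[\gamma]_{\mathrm p}}\prod_{j=n}^\infty\left(1-e^{-j(\ell_\gamma+i\theta_\gamma)}e^{-s\ell_\gamma}\right),
\end{equation}
where $[\gamma]_{\mathrm p}$ runs over the primitive conjugacy classes of $\Gamma$. He relates $F_n(0)$ to $\mathbb V(\M)$ and to the torsion of a symmetric power of the holonomy \cite[Theorems 1.1 and 3.8]{P}. We take two ideas from his proof. The first is that a product in $q$ alone, without $\bar q$, retains the complex volume in its value at $s=0$. The second is that a non-unitary flat bundle should be coupled to a non-selfadjoint operator, for which the trace formula keeps its usual form.

Park applies the second idea to representations of $G$, but it works for any representation $\chi$ of $\Gamma$. So we put
\begin{equation}\label{e:def-Q}
F^{\pm}_\chi(s)=\prod_{[\gamma]_{\mathrm p}}\prod_{j=1}^\infty\det\left(\mathrm{Id}-\chi(\gamma)e^{-j(\ell_\gamma\pm i\theta_\gamma)}e^{-s\ell_\gamma}\right),\qquad Q_\chi(s)=\frac{F^+_\chi(s)}{F^-_\chi(s)}.
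\end{equation}
The value $Q_\chi(0)$ turns out to contain the volume of $\chi$. If $\chi$ is a Galois conjugate of the adjoint holonomy, then $\tr\chi(\gamma)$ is a Galois conjugate of $1+q_\gamma+q_\gamma^{-1}$. Hence $Q_\chi$ can be written down from the complex length spectrum without knowing the group. This observation gives our main result. Let $[\M]\in H_3(G,\Z)$ be the image of the fundamental class in the homology of $G$ as a discrete group.

\begin{theorem}\label{t:main}
Let $\M_1,\M_2$ be closed oriented hyperbolic $3$-manifolds.
\begin{enumerate}
\item If they have the same complex length spectrum, then $[\M_1]=[\M_2]$ in $H_3(G,\Z)$.
\item If their complex length spectra agree after some of the numbers $q$ are replaced by $\bar q$, then $\M_1$ and $\M_2$ are scissors congruent.
\end{enumerate}
\end{theorem}

The Laplacian on functions carries less information a priori, and for orbifolds it really does \cite{BP}. The next theorem shows that the loss is harmless when the trace field has a large Galois group. No assumption is made on the second manifold.

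\begin{theorem}\label{t:laplace}
Assume that $\M_1$ has integral traces, that its invariant trace field has degree $d\geq7$, and that $\Gal(\Qb/\Q)$ acts $3$-transitively on the embeddings of this field, for example as $S_d$ or $A_d$. Let $\M_2$ be a closed orientable hyperbolic $3$-manifold whose Laplacian on functions has the same spectrum. Then $\M_1$ and $\M_2$ are scissors congruent, and $[\M_1]=[\M_2]$ for a suitable orientation of $\M_2$. If the lengths of their closed geodesics also agree with multiplicities, then so do their complex length spectra.
\end{theorem}

Both theorems rest on the following formula. The volume $\Vol(\rho)$ is defined in \eqref{e:def-vol}.

\begin{theorem}\label{t:formula}
For every homomorphism $\rho:\Gamma\to G$, the function $Q_{\Ad\rho}(s)$ extends meromorphically to $\C$, has no zero or pole at $s=0$, and satisfies
\begin{equation}\label{e:formula}
\left|Q_{\Ad\rho}(0)\right|=\exp\left(-\frac4\pi\Vol(\rho)\right).
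\end{equation}
\end{theorem}

\begin{remark}
The analysis behind Theorem \ref{t:formula} is largely known. For trivial $\chi$, the quotient $Q_\chi$ is Millson's zeta function \cite{Mi}, and unitary twists are treated in \cite{MS,BO}. The trace formula for non-unitary twists is due to M\"uller \cite{Mu}, and Spilioti \cite{Sp} found the eta invariant in the corresponding functional equation. The imaginary part of that eta invariant is studied in \cite[III]{APS} and \cite{JW,MZ}. We include proofs of what we use. The new step is to apply these tools to the Galois conjugates of the holonomy. For Theorem \ref{t:laplace} we also borrow from \cite{CHLR,PR} the idea of applying Galois automorphisms to an equality of lengths.
\end{remark}

\begin{remark}
By Theorem \ref{t:main}(1), the two holonomies extend over an oriented cobordism between $\M_1$ and $\M_2$. The hypothesis of Theorem \ref{t:main}(2) holds if the moduli of the torsions of all large even symmetric powers of the holonomies agree \cite{MP}. So these torsions also determine the scissors congruence class.
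\end{remark}

Reid's question and Hilbert's third problem are not solved here. We also do not know whether the hypothesis of Theorem \ref{t:laplace} can be dropped, or how often it holds. Its integrality part is automatic for non-Haken manifolds, by a theorem of Bass (see \cite[Chapter 5]{MR}). It would be interesting to extend Theorem \ref{t:main} to manifolds with cusps.

The paper is organized as follows. Section 2 collects the background. In Section 3 we expand the twisted Zograf products and evaluate them for the holonomy. In Section 4 we relate them to a complex eta invariant and prove Theorem \ref{t:formula}. Theorems \ref{t:main} and \ref{t:laplace} are proved in Section 5.

\section{Basic Materials}

\subsection{Complex lengths}
We fix an orientation of $\Hy$. Let $\Gamma\subset G$ be discrete, cocompact and torsion free. Reversing the orientation of $\M=\Gamma\backslash\Hy$ amounts to replacing $\Gamma$ by its complex conjugate. A nontrivial $\gamma\in\Gamma$ is conjugate in $G$ to the map $w\mapsto q_\gamma w$, where $q_\gamma=e^{\ell_\gamma+i\theta_\gamma}$ and $\ell_\gamma>0$. It is the $n_\gamma$-th power of a primitive element. We put
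\[
x_\gamma=q_\gamma+q_\gamma^{-1}=(\tr\gamma)^2-2,\qquad D(\gamma)=e^{-\ell_\gamma}|q_\gamma-1|^2 ,
\]
so that $\tr\Ad(\gamma)=1+x_\gamma$. For $|q|>1$, define
\begin{equation}\label{e:def-m}
m_\Gamma(q)=\sum_{[\gamma]:\ q_\gamma=q}\frac1{n_\gamma}\ \in\Q ,
\end{equation}
where the sum is over all nontrivial conjugacy classes. The complex length spectrum determines $m_\Gamma$, and the converse follows by induction on $|q|$. The spectrum up to conjugation, as in Theorem \ref{t:main}(2), determines $m_\Gamma(q)+m_\Gamma(\bar q)$.

By rigidity we may and do assume that $\Gamma\subset\PSL(2,\Qb)$, with $\Qb\subset\C$. The \emph{invariant trace field} $k_\Gamma=\Q(x_\gamma:\gamma\in\Gamma)$ is a number field not contained in $\R$ \cite[Chapter 3]{MR}. We say that $\Gamma$ has \emph{integral traces} if every $x_\gamma$ is an algebraic integer. Equivalently, every $q_\gamma$ is an algebraic unit.

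\subsection{Group homology and scissors congruence}
Let $\mathcal P(\Hy)$ be the abelian group generated by the compact polytopes of $\Hy$, modulo subdivision and isometry. Fix a point $o\in\Hy$ in the mirror of the reflection induced by complex conjugation $c$. Send a homogeneous $3$-chain $(g_0,\dots,g_3)$ of $G$ to the geodesic simplex with vertices $g_0o,\dots,g_3o$, taken with the sign of its orientation. This defines a homomorphism
\[
\psi:H_3(G,\Z)\to\mathcal P(\Hy),
\]
and $\psi[\M]$ is the class of a fundamental polyhedron of $\M$ \cite{Du,N98}. Since the reflection reverses orientation,
\begin{equation}\label{e:psi-c}
\psi\circ c_*=-\psi .
\end{equation}
Composing $\psi$ with the volume gives $\vol:H_3(G,\Z)\to\R$. For a homomorphism $\rho:\Gamma\to G$, let $\rho_*[\M]$ be the image under $\rho$ of the fundamental class in $H_3(\Gamma,\Z)$. The volume of $\rho$ is
\begin{equation}\label{e:def-vol}
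\Vol(\rho)=\vol(\rho_*[\M])=\int_\M f^*d\vol_{\Hy},
\end{equation}
where $f:\Hy\to\Hy$ is any smooth $\rho$-equivariant map. We use the following known results.

\begin{proposition}\label{p:known}\hfill
\begin{enumerate}
\item If $\xi\in H_3(\PSL(2,\Qb),\Z)$ satisfies $\vol(\sigma_*\xi)=0$ for all $\sigma\in\Gal(\Qb/\Q)$, then the image of $\xi$ in $H_3(G,\Z)$ has finite order.
\item There is a homomorphism $\hat c:H_3(G,\Z)\to\C/\pi^2\Z$ which is injective on the torsion subgroup and satisfies $\hat c\,[\M]=i\,\mathbb V(\M)$.
\item The group $\mathcal P(\Hy)$ is torsion free. Polytopes with the same class in it are scissors congruent.
\end{enumerate}
\end{proposition}

For (1), the natural map from $H_3(\PSL(2,\Qb),\Z)$ to the Bloch group of $\Qb$ has torsion kernel, and it identifies $\vol$ with the Bloch--Wigner dilogarithm \cite{DS}. The image of $\xi$ is defined over a number field, where the regulator has finite kernel by Borel and Suslin \cite{Bo,Su}; see also \cite{NY}. Part (2) is proved in \cite{N04}. The first statement of (3) is due to Dupont, Sah and Suslin, and the second to Zylev; see \cite{Du,N98}.

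\subsection{Odd signature operator}
On $\Omega^0(\M)\oplus\Omega^1(\M)$ consider
\[
B(f,\alpha)=\pm\,(d^*\alpha,\ df+\star\, d\alpha),
\]
where the sign is fixed below. This is the spin Dirac operator twisted by the spinor bundle, which has rank $2$. Its eta invariant $\eta(B)$ satisfies
\begin{equation}\label{e:APS}
2\,\mathrm{CS}(\M)\equiv\pm3\,\eta(B)\pmod{\Z}
\end{equation}
with a universal sign \cite[II]{APS}. For a vector bundle with any connection $\nabla$, not necessarily unitary, we write $B(\nabla)$ for the twisted Dirac operator. If $\nabla$ is the flat connection of a finite dimensional representation $\chi$ of $\Gamma$, we write $B_\chi$. Then $B_\chi^2$ is the non-selfadjoint Laplacian $\Delta_0^\flat\oplus\Delta_1^\flat$ of \cite{P}.

\subsection{Selberg trace formula}
The following is the odd counterpart of the heat trace formula in \cite[Section 2]{P}; compare \cite{Mu,Sp}.

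\begin{proposition}\label{p:trace}
For a universal choice of the sign of $B$, and for all $\chi$ and $t>0$,
\begin{equation}\label{e:trace}
\Tr\left(B_\chi e^{-tB_\chi^2}\right)=\sum_{[\gamma]\neq[e]}\frac{\ell_\gamma\tr\chi(\gamma)\sin\theta_\gamma}{n_\gamma D(\gamma)}\cdot\frac{\ell_\gamma\,e^{-\ell_\gamma^2/4t}}{2\sqrt\pi\,t^{3/2}}.
\end{equation}
\end{proposition}

\begin{proof}
The lift of $B_\chi$ to $\Hy$ is $\tilde B\otimes\mathrm{Id}$, where $\tilde B$ is the untwisted operator. The heat kernel of $\tilde B^2$ and its derivatives have Gaussian decay, while $\|\chi(\gamma)\|\leq Ce^{Cd(o,\gamma o)}$ because $\Gamma$ is cocompact. So the $\Gamma$-translates of this kernel, weighted by $\chi(\gamma)$, have a smooth sum. By uniqueness for the heat equation, the sum is the kernel of $e^{-tB_\chi^2}$.

Apply $B_\chi$, integrate over the diagonal and collect conjugacy classes. The class $[\gamma]$ contributes $\tr\chi(\gamma)$ times the orbital integral of the kernel of $\tilde Be^{-t\tilde B^2}$. These integrals do not involve $\chi$ and are computed in \cite{Mi,MS}. The one for the identity vanishes. For the appropriate sign of $B$, the others are
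\[
\frac{\ell_\gamma}{n_\gamma D(\gamma)}\cdot\frac1{2\pi}\int_\R\lambda e^{-t\lambda^2}\,2\cos(\ell_\gamma\lambda-\theta_\gamma)\,d\lambda .
\]
Evaluating the Gaussian integral gives \eqref{e:trace}.
\end{proof}

We also need the classical formula for the Laplacian on functions,
\begin{equation}\label{e:trace0}
\Tr\left(e^{-t(\Delta_0-1)}\right)=\frac{\Vol(\M)}{(4\pi t)^{3/2}}+\sum_{[\gamma]\neq[e]}\frac{\ell_\gamma}{n_\gamma D(\gamma)}\cdot\frac{e^{-\ell_\gamma^2/4t}}{\sqrt{4\pi t}}.
\end{equation}

\section{Zeta functions}

The eigenvalues of $\chi(\gamma)$ are bounded by $e^{C\ell_\gamma}$, and the number of classes with $\ell_\gamma\leq T$ is $O(e^{2T})$. Hence the products \eqref{e:def-Q} converge absolutely for $\mathrm{Re}(s)\gg0$, and they tend to $1$ as $s\to+\infty$. For trivial $\chi$, the product $F^+_\chi$ is $F_1$ of \eqref{e:zograf}.

\begin{proposition}\label{p:logQ}
For $\mathrm{Re}(s)\gg0$,
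\begin{equation}\label{e:logQ}
\log Q_\chi(s)=\sum_{[\gamma]\neq[e]}\frac{\tr\chi(\gamma)}{n_\gamma}\,\frac{q_\gamma-\bar q_\gamma}{|q_\gamma-1|^2}\,e^{-s\ell_\gamma}
=2i\sum_{[\gamma]\neq[e]}\frac{\tr\chi(\gamma)\sin\theta_\gamma}{n_\gamma D(\gamma)}\,e^{-s\ell_\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
Expanding the logarithm and summing the geometric series in $j$ gives
\[
\log F^+_\chi(s)=-\sum_{[\gamma]\neq[e]}\frac{\tr\chi(\gamma)}{n_\gamma}\,\frac{e^{-s\ell_\gamma}}{q_\gamma-1}.
\]
Subtract the same expression with $\bar q_\gamma$ in the denominator.
\end{proof}

For the holonomy itself, $Q_\chi(0)$ can be computed by the method of \cite[Section 3]{P}. This computation will fix the constant in Theorem \ref{t:formula}. For an even integer $\nu$, the Selberg zeta function
\[
Z(\nu,s)=\prod_{[\gamma]_{\mathrm p}}\prod_{a,b\geq0}\left(1-e^{i\nu\theta_\gamma/2}\,q_\gamma^{-a}\,\bar q_\gamma^{\,-b}\,e^{-s\ell_\gamma}\right)
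\]
extends meromorphically to $\C$. By \cite[Theorem 3.18]{BO}, there is $\eta_\nu\in\R$ such that
\begin{equation}\label{e:funct}
Z(\nu,1+s)=e^{i\pi\eta_\nu}\exp\left(\frac{\Vol(\M)}{\pi}\Big(\frac{s^3}3-\frac{\nu^2s}4\Big)\right)Z(-\nu,1-s).
\end{equation}

\begin{proposition}\label{p:holonomy}
Let $\rho$ be the inclusion $\Gamma\subset G$. Then $|Q_{\Ad\rho}(0)|=\exp\left(-\frac4\pi\Vol(\M)\right)$.
\end{proposition}

\begin{proof}
Write $Z_\chi(\nu,s)$ for the Selberg zeta function twisted by $\chi$. Cancelling the factors with $a,b\geq1$ shows that
\[
F_\chi^\pm(s)=\frac{Z_\chi(\mp2,s+1)}{Z_\chi(0,s+2)}.
\]
For $\chi=\Ad\rho$, the eigenvalues of $\chi(\gamma)$ are $q_\gamma,1,q_\gamma^{-1}$. So $Z_\chi(\nu,s)=Z(\nu+2,s-1)Z(\nu,s)Z(\nu-2,s+1)$, and
\[
Q_{\Ad\rho}(s)=\frac{Z(0,s)}{Z(0,s+2)}\cdot\frac{Z(-2,s+1)}{Z(2,s+1)}\cdot\frac{Z(-4,s+2)}{Z(4,s)}.
\]
Apply \eqref{e:funct} to the three numerators. Each quotient becomes an exponential factor times $h(-s)/h(s)$ for a nonzero meromorphic function $h$, and $h(-s)/h(s)\to\pm1$ as $s\to0$. At $s=0$ the exponential factors have moduli $\exp(a\Vol(\M)/\pi)$ with $a=-\frac13$, $0$ and $\frac13-4$. These three numbers add up to $-4$.
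\end{proof}

\section{Eta invariant and Volume}

\subsection{A holomorphic eta invariant}
Let $\nabla$ be the flat connection of $\chi$, and choose a Hermitian metric on the bundle. Write $\nabla=\nabla^u+A$, where $\nabla^u$ is unitary and $A$ is a $1$-form with values in the selfadjoint endomorphisms. For $z\in\C$, put
\[
\nabla_z=\nabla^u+zA,\qquad B_z=B(\nabla_z),\qquad\Theta_z(t)=\Tr\left(B_ze^{-tB_z^2}\right).
\]
Then $B_1=B_\chi$. For $z\in i\R$ the connection $\nabla_z$ is unitary and $B_z$ is selfadjoint. The skew-adjoint and selfadjoint parts of the equation $\nabla^2=0$ are $(\nabla^u)^2=-A^2$ and $d^{\nabla^u}A=0$. Hence the curvature of $\nabla_z$ is
\begin{equation}\label{e:curv}
\nabla_z^2=(z^2-1)A^2 .
\end{equation}

\begin{lemma}\label{l:small}
We have $\Theta_z(t)=O(t^{1/2})$ as $t\to0$, locally uniformly in $z$.
\end{lemma}

\begin{proof}
The operator $B_z^2$ is of Laplace type and depends polynomially on $z$. So there is a locally uniform expansion $\Theta_z(t)\sim\sum_{j\geq0}a_j(z)t^{(j-4)/2}$ in which the $a_j$ are polynomials \cite[Chapter 1]{Gi}. For a Dirac operator twisted by a unitary connection in odd dimension, the trace is $O(t^{1/2})$ by \cite[Theorem 2.4]{BF}. Thus $a_0,\dots,a_4$ vanish on $i\R$, and therefore identically.
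\end{proof}

The operator $B_z$ is a bounded perturbation of a selfadjoint elliptic operator, so its spectrum is discrete and lies in a horizontal strip. Let $r>0$ be different from $\mathrm{Re}(\lambda^2)$ for every eigenvalue $\lambda$. The eigenvalues with $\mathrm{Re}(\lambda^2)<r$, repeated with algebraic multiplicity, form a finite set $S(z,r)$. Put
\[
\Theta_{z,r}(t)=\Theta_z(t)-\sum_{\lambda\in S(z,r)}\lambda e^{-t\lambda^2}.
\]
This is the trace of $B_ze^{-tB_z^2}$ on the complementary spectral subspace, so it is $O(e^{-rt})$ as $t\to\infty$. It is bounded near $t=0$ by Lemma \ref{l:small}. We define
\begin{equation}\label{e:def-Phi}
\Phi(z)=(-1)^{|S(z,r)|}\exp\left(i\sqrt\pi\int_0^\infty t^{-1/2}\,\Theta_{z,r}(t)\,dt\right).
\end{equation}
If $\mathrm{Re}(\lambda^2)>0$, then $\sqrt\pi\int_0^\infty t^{-1/2}\lambda e^{-t\lambda^2}dt=\pm\pi$. Hence $\Phi(z)$ does not depend on $r$. Taking $r$ small, we get
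\begin{equation}\label{e:Phi-eta}
\Phi(z)=\exp\big(i\pi(\eta(B_z)+\dim\ker B_z)\big)\qquad\text{for }z\in i\R .
\end{equation}

\begin{proposition}\label{p:Phi}
There is a universal sign $\varepsilon$ such that, for all $z\in\C$,
\begin{equation}\label{e:Phi}
\Phi(z)=\Phi(0)\exp\left(\frac{\varepsilon i}\pi\Big(\frac{z^3}3-z\Big)\int_\M\tr A^3\right).
\end{equation}
\end{proposition}

\begin{proof}
Near a given point we can use one value of $r$. There the spectral projection for $S(z,r)$ is holomorphic in $z$ and has constant rank, and the two bounds on $\Theta_{z,r}$ are uniform. So $\Phi$ is entire, and it suffices to prove \eqref{e:Phi} for $z\in i\R$.

For such $z$, apply the index theorem of \cite[I]{APS} to the product of $\M$ with the segment from $0$ to $z$. Use the product metric and the unitary connection formed by the $\nabla_w$, parametrized to be constant near the ends. The $\hat A$-form and the Chern character form of the spinor bundle are pulled back from $\M$, and their product is the constant $2$. Hence $\frac12(\eta+\dim\ker)$ changes, modulo $\Z$ and up to a universal sign, by
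\[
2\cdot\frac1{4\pi^2}\int_0^z\int_\M\tr\left(A\wedge\nabla_w^2\right)dw=\frac1{2\pi^2}\Big(\frac{z^3}3-z\Big)\int_\M\tr A^3 .
\]
Here we used \eqref{e:curv}. Multiplying by $2\pi i$ and using \eqref{e:Phi-eta} gives \eqref{e:Phi}.
\end{proof}

\subsection{The value at zero}

\begin{proposition}\label{p:value}
The function $Q_\chi$ extends meromorphically to $\C$, and $Q_\chi(0)=\pm\Phi(1)$.
\end{proposition}

\begin{proof}
For $s,\ell>0$ we have
\[
\int_0^\infty e^{-ts^2}\,\frac{\ell\,e^{-\ell^2/4t}}{2\sqrt\pi\,t^{3/2}}\,dt=e^{-s\ell}.
\]
So, for large real $s$, the formulae \eqref{e:trace} and \eqref{e:logQ} give
\[
\frac{d}{ds}\log Q_\chi(s)=-2i\int_0^\infty e^{-ts^2}\,\Theta_1(t)\,dt ,
\]
where absolute convergence justifies the exchange of sum and integral. An eigenvalue $\lambda\in S(1,r)$ contributes
\[
\frac{-2i\lambda}{s^2+\lambda^2}=\frac{d}{ds}\log\frac{s+i\lambda}{s-i\lambda}
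\]
to the right hand side. Integrating from $s$ to $+\infty$, we obtain
\begin{equation}\label{e:continuation}
Q_\chi(s)=\prod_{\lambda\in S(1,r)}\frac{s+i\lambda}{s-i\lambda}\cdot\exp\left(2i\int_0^\infty\Theta_{1,r}(t)\Big(\frac{\sqrt\pi}{2\sqrt t}-\int_0^se^{-tu^2}du\Big)dt\right).
\end{equation}
The inner integral has modulus at most $|s|\,e^{t(\mathrm{Im}\,s)^2}$. Hence the exponential is holomorphic in the strip $|\mathrm{Im}\,s|<\sqrt r$. Since $r$ can be arbitrarily large, $Q_\chi$ is meromorphic on $\C$. At $s=0$, a factor of the finite product equals $-1$ if $\lambda\neq0$, and it is identically $1$ if $\lambda=0$. Comparing with \eqref{e:def-Phi} finishes the proof.
\end{proof}

For the trivial character $\mathbf 1$ we can take $A=0$, and we recover Millson's formula
\begin{equation}\label{e:millson}
Q_{\mathbf 1}(0)^2=e^{2\pi i\eta(B)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:formula}]
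Each point of $\Hy$ defines a Hermitian inner product on $\mathfrak{sl}(2,\C)$, equivariantly under $G$. So a smooth $\rho$-equivariant map $f:\Hy\to\Hy$ gives a metric on the flat bundle of $\chi=\Ad\rho$. For this metric, $A$ is the pullback by $f$ of a fixed $G$-equivariant form on $\Hy$. Thus $\tr A^3$ is the pullback of a $G$-invariant $3$-form, which is a constant multiple of $d\vol_{\Hy}$.

We have $|\Phi(0)|=1$ by \eqref{e:Phi-eta}. Propositions \ref{p:Phi} and \ref{p:value}, together with \eqref{e:def-vol}, now show that $Q_{\Ad\rho}(0)$ is finite and nonzero, and that
\[
\log|Q_{\Ad\rho}(0)|=\kappa\,\Vol(\rho)
\]
for a real constant $\kappa$ independent of $\rho$. Proposition \ref{p:holonomy} gives $\kappa=-4/\pi$.
\end{proof}

\section{Proof of Main theorems}

Let $\M_j=\Gamma_j\backslash\Hy$ with $\Gamma_j\subset\PSL(2,\Qb)$ for $j=1,2$. We write $m_j$ for the function \eqref{e:def-m} and $k_j$ for the invariant trace field.

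\subsection{Complex length spectrum}
Theorem \ref{t:main} is contained in the following statement, in which the geodesics with real $q$ play no role.

\begin{proposition}\label{p:master}\hfill
\begin{enumerate}
\item If $m_1(q)=m_2(q)$ for all $q\notin\R$, then $[\M_1]=[\M_2]$.
\item If $m_1(q)+m_1(\bar q)=m_2(q)+m_2(\bar q)$ for all $q\notin\R$, then $\M_1$ and $\M_2$ are scissors congruent.
\end{enumerate}
\end{proposition}

\begin{proof}
An element $\sigma\in\Gal(\Qb/\Q)$, applied to the matrix entries, defines a representation $\rho_{j,\sigma}:\Gamma_j\to G$. It satisfies $\tr\Ad\rho_{j,\sigma}(\gamma)=1+\sigma(x_\gamma)$. Write $Q_{j,\sigma}$ for $Q_{\Ad\rho_{j,\sigma}}$. By \eqref{e:logQ},
\begin{equation}\label{e:Qsigma}
\log Q_{j,\sigma}(s)=\sum_{q}m_j(q)\,\big(1+\sigma(q+q^{-1})\big)\,\frac{q-\bar q}{|q-1|^2}\,|q|^{-s}
\end{equation}
for $\mathrm{Re}(s)\gg0$, and the terms with real $q$ vanish. We regard $[\M_j]$ as a class of $\PSL(2,\Qb)$. Then Theorem \ref{t:formula} reads
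\begin{equation}\label{e:regulator}
\vol\big(\sigma_*[\M_j]\big)=-\frac\pi4\log|Q_{j,\sigma}(0)| .
\end{equation}

(1) By \eqref{e:Qsigma} and analytic continuation, $Q_{1,\sigma}=Q_{2,\sigma}$ for every $\sigma$. So $\xi=[\M_1]-[\M_2]$ satisfies $\vol(\sigma_*\xi)=0$ for every $\sigma$. By Proposition \ref{p:known}(1), it has finite order in $H_3(G,\Z)$.

The case $\sigma=1$ shows that the two volumes are equal. The two functions $Q_{\mathbf 1}$ also agree, by \eqref{e:logQ}. Hence the eta invariants agree modulo $\Z$ by \eqref{e:millson}, and $\mathbb V(\M_1)=\mathbb V(\M_2)$ in $\C/i\pi^2\Z$ by \eqref{e:APS}. Thus $\hat c(\xi)=0$, and $\xi=0$ by Proposition \ref{p:known}(2).

(2) Recall that $c$ denotes complex conjugation. By \eqref{e:Qsigma},
\[
\log\frac{Q_{j,\sigma}(s)}{Q_{j,\sigma c}(s)}=\sum_qm_j(q)\,\big(\sigma(q+q^{-1})-\sigma(\bar q+\bar q^{\,-1})\big)\,\frac{q-\bar q}{|q-1|^2}\,|q|^{-s}.
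\]
The coefficient of $m_j(q)$ does not change when $q$ is replaced by $\bar q$. So the sum depends only on the numbers $m_j(q)+m_j(\bar q)$ with $q\notin\R$, and it is the same for $j=1,2$. By \eqref{e:regulator}, the class
\[
\xi=(1-c_*)\big([\M_1]-[\M_2]\big)
\]
satisfies $\vol(\sigma_*\xi)=0$ for every $\sigma$. It therefore has finite order in $H_3(G,\Z)$. By \eqref{e:psi-c}, we have $\psi(\xi)=2(\psi[\M_1]-\psi[\M_2])$. Proposition \ref{p:known}(3) now shows that the two fundamental polyhedra are scissors congruent.
\end{proof}

\subsection{Spectrum of the Laplacian}
From now on we assume the hypotheses of Theorem \ref{t:laplace}. Compare the two formulae \eqref{e:trace0} as $t\to0$, one length at a time. The volumes are equal, and
\begin{equation}\label{e:relation}
\sum_{|q|=R}\frac{m_1(q)-m_2(q)}{|q-1|^2}=0\qquad\text{for every }R>1 .
\end{equation}
Since $m_j\geq0$, the two manifolds have the same set of lengths. The coefficients in \eqref{e:relation} are rational, and we will use this to separate its terms.

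Let $q$ be algebraic with $|q|>1$. If $\tau\in\Gal(\Qb/\Q)$ fixes $x=q+q^{-1}$, then $\tau(q)=q^{\epsilon_q(\tau)}$ with $\epsilon_q(\tau)=\pm1$. The sign $\epsilon_q$ is the character by which $\tau$ acts on $q-q^{-1}=\sqrt{x^2-4}$.

\begin{lemma}\label{l:signs}
Let $q,q'$ be algebraic with $|q|=|q'|>1$, and put $x=q+q^{-1}$ and $x'=q'+q'^{-1}$. Let $\tau$ fix $x,\bar x,x',\bar x'$. Then $q'\in\{\pm q,\pm\bar q\}$, or
\[
\epsilon_q(\tau)=\epsilon_{\bar q}(\tau)=\epsilon_{q'}(\tau)=\epsilon_{\bar q'}(\tau).
\]
\end{lemma}

\begin{proof}
Apply $\tau$ to $q\bar q=q'\bar q'$ and take absolute values. This gives $\epsilon_q(\tau)+\epsilon_{\bar q}(\tau)=\epsilon_{q'}(\tau)+\epsilon_{\bar q'}(\tau)$. If the common value is $\pm2$, the four signs are equal. If it is $0$, the transformed equation says $q'/\bar q'=(q/\bar q)^{\pm1}$. Multiplying by $q'\bar q'=q\bar q$, we get $q'^2=q^2$ or $q'^2=\bar q^2$.
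\end{proof}

\begin{lemma}\label{l:field}
The group $\Gamma_2$ has integral traces, and $k_2=k_1$ or $k_2=\bar k_1$.
\end{lemma}

\begin{proof}
Let $K\subset\C$ be a finite Galois extension of $\Q$ containing $k_1$ and $k_2$. Call $\gamma\in\Gamma_j$ \emph{generic} if $\Q(x_\gamma)=k_j$ and $(x_\gamma^2-4)(\bar x_\gamma^2-4)$ is not a square in $K$. We first show that the generic elements contain a coset $\gamma_0\Gamma'$ of a subgroup $\Gamma'$ of finite index.

The subgroup $\Gamma_j^{(2)}$ generated by the squares has finite index. Its trace field and invariant trace field are both $k_j$, and its preimage in $\mathrm{SL}(2,\C)$ lies in a quaternion algebra over $k_j$ \cite[Chapter 3]{MR}. Let $p$ be a large prime which splits completely in $K$, and let $\mathfrak P$ be a prime of $K$ above $p$. By strong approximation \cite{W}, reduction at the primes of $k_j$ above $p$ gives a surjection
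\[
\Gamma_j^{(2)}\to\prod_{\iota:k_j\to K}\PSL(2,\mathbb F_p).
\]
The function $x=\tr^2-2$ of the $\iota$-component of $\gamma$ is $\iota(x_\gamma)$ modulo $\mathfrak P$. The inclusion and its complex conjugate are different embeddings of $k_j$. Since $p$ is large, we can choose $\gamma_0$ whose components have pairwise distinct values of $x$, with $x^2-4$ a nonzero square at the inclusion and a nonsquare at its conjugate. If $\Gamma'$ is the kernel of the surjection, every element of $\gamma_0\Gamma'$ is generic.

Let $\gamma\in\Gamma_2$ be generic, and take $\gamma_1\in\Gamma_1$ of the same length. Some $\tau\in\Gal(\Qb/K)$ has $\epsilon_{q_\gamma}(\tau)\neq\epsilon_{\bar q_\gamma}(\tau)$. By Lemma \ref{l:signs}, $x_\gamma\in\{\pm x_{\gamma_1},\pm\bar x_{\gamma_1}\}$. So $x_\gamma$ is an algebraic integer, and $k_2$ is contained in $k_1$ or $\bar k_1$. Exchanging the two groups shows that the degrees are equal, which proves the claim about fields.

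Now lift elements of $\Gamma_2$ to $\mathrm{SL}(2,\Qb)$. We have seen that all traces on $\gamma_0\Gamma'$ are integral. As $\Gamma'$ is irreducible, it spans the matrix algebra, so $\mathrm{Id}=\sum_{i=1}^4a_i\delta_i\gamma_0$ with $a_i\in\Qb$ and $\delta_i\in\Gamma'$. For $\delta\in\Gamma'$ we get
\[
\tr\delta=\sum_{i=1}^4a_i\tr(\gamma_0\delta\delta_i).
\]
Thus the traces on $\Gamma'$ have a common denominator. Applying this to all powers of $\delta$ shows that its eigenvalues are algebraic integers. Every element of $\Gamma_2$ has a power in $\Gamma'$, so $\Gamma_2$ has integral traces.
\end{proof}

We orient $\M_2$ so that $k_2=k_1$, and denote this field by $k$. The Galois group is $2$-transitive on the embeddings of $k$, and the stabilizer of the inclusion is $2$-transitive on the other embeddings. Both actions are therefore primitive. This gives two facts.
\begin{enumerate}
\item[(a)] The only subfields of $k$ are $\Q$ and $k$. In particular $k\cap\R=\Q$.
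\item[(b)] We have $[k\bar k:k]=d-1\geq6$, and no field lies strictly between $k$ and $k\bar k$.
\end{enumerate}

\begin{lemma}\label{l:independent}
Let $q_1,\dots,q_N$ be distinct algebraic units of the same modulus $R>1$, with $q_j+q_j^{-1}\in k$. If $q_1\notin\R$, then the numbers $|q_j-1|^{-2}$ are linearly independent over $\Q$.
\end{lemma}

\begin{proof}
Put $q=q_1$, $x=q+q^{-1}$, $L=k(q)$ and $u_j=q_j/q$. Since $|q|>1$ and $q\notin\R$, the number $x$ is not real. So $\Q(x)=k$ by (a). Hence $k(\bar x)=k\bar k$, and $\bar x\notin k$ by (b).

We claim that $\epsilon_{q_j}=\epsilon_q$ on $\Gal(\Qb/k)$. This is clear if $q_j=\pm q$, and $q_j=\pm\bar q$ is impossible because $\bar x\notin k$. In the remaining case, Lemma \ref{l:signs} shows that the character $\epsilon_q\epsilon_{q_j}$ is trivial on $\Gal(\Qb/k\bar k)$. It then defines an extension of $k$ of degree at most $2$ inside $k\bar k$. By (b) this extension is trivial, which proves the claim.

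It follows that every $\tau\in\Gal(\Qb/k)$ sends $u_j$ to $u_j^{\epsilon_q(\tau)}$. Hence $u_j\in L$ and $u_j+u_j^{-1}\in k$. Since $|u_j|=1$, the latter number lies in $k\cap\R=\Q$ and in $[-2,2]$. It is also an algebraic integer. So $u_j$ is a root of unity of order $1,2,3,4$ or $6$. The same argument applies to $u_i/u_j$. Therefore the $u_j$ are all fourth roots of unity or all sixth roots of unity, and $N\leq6$.

Suppose that $\sum_jb_j|q_j-1|^{-2}=0$ with $b_j\in\Q$ not all zero. As $\bar u_j=u_j^{-1}$, this says that $\bar q$ is a zero of
\[
w\ \longmapsto\ \sum_{j=1}^N\frac{b_ju_j}{(u_jq-1)(w-u_j)} .
\]
This rational function has coefficients in $L$. It is nonzero because the $u_j$ are distinct, and its numerator has degree at most $5$. Hence $[L(\bar x):L]\leq5$. On the other hand, $L/k$ is Galois of degree at most $2$, and $L\cap k\bar k=k$ by (b). So $[L(\bar x):L]=[k\bar k:k]\geq6$, a contradiction.
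\end{proof}

\begin{proof}[Proof of Theorem \ref{t:laplace}]
By Lemma \ref{l:field} and our choice of orientation, every $q$ that occurs in $\Gamma_1$ or $\Gamma_2$ is an algebraic unit with $q+q^{-1}\in k$. Let $q\notin\R$ be one of them. Apply Lemma \ref{l:independent} to the finitely many numbers of modulus $|q|$ that occur in either group. The relation \eqref{e:relation} then gives $m_1(q)=m_2(q)$. By Proposition \ref{p:master}, we have $[\M_1]=[\M_2]$ and the two manifolds are scissors congruent.

Assume in addition that the lengths agree with multiplicities. Fix $R>1$ and put $\mu_\pm=m_1(\pm R)-m_2(\pm R)$. The non-real terms have already been matched, so this assumption and \eqref{e:relation} give
\[
\mu_++\mu_-=0,\qquad\frac{\mu_+}{(R-1)^2}+\frac{\mu_-}{(R+1)^2}=0 .
\]
Hence $\mu_\pm=0$. Thus $m_1=m_2$, and the complex length spectra are equal.
\end{proof}

\end{document}
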